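\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\param}{\mathfrak{p}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\uL}{\underline{\Lambda}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
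\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\numberwithin{equation}{section}
\title[Modular categories $\mathcal{O}$ for Cherednik algebras]{Characters and Koszulity in modular categories $\mathcal{O}$ for rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the modular category $\OCat$ for the rational Cherednik algebra of an arbitrary complex reflection group in characteristic $p\gg0$. For a parameter in any $p$-alcove, we prove that its highest weight subquotients are Koszul, and we compute the characters and dimensions of all simple objects by an explicit recursion of Kazhdan--Lusztig type. These are the Cherednik versions of Losev's Koszulity conjecture and of Lusztig's character formula. The proof needs neither a symplectic resolution nor a constructible model. We establish Hodge--Riemann relations for a class of deformed highest weight algebras, and show that this class is closed under wall-crossing.
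\end{abstract}
\maketitle

\section{Introduction}
In \cite{L1} Losev attached modular categories $\OCat$ to quantized symplectic resolutions, one for each alcove. He showed that adjacent alcoves are related by a partial Ringel duality, and conjectured that these categories are Koszul. For $T^*(G/B)$ Koszulity is closely tied to Lusztig's character formula, see \cite{AJS,BM}. We prove Koszulity and a character formula for all rational Cherednik algebras.

\subsection{Representations in characteristic $p\gg0$}
Let $W\subset\operatorname{GL}(\h)$ be a complex reflection group and $n=\dim\h$. A reflection hyperplane $H=\ker\alpha_H$ has a cyclic pointwise stabilizer $W_H$, with primitive idempotents $\epsilon_\chi\in\C W_H$. Put $a_H=|W_H|\sum_{\chi\ne1}k_{H,\chi}\epsilon_\chi$, where the collection $k=(k_{H,\chi})$ is $W$-invariant. Let $r$ be the number of independent parameters.

The Cherednik algebra $H_{t,k}$ of \cite{EG,GGOR} is generated by $W$, $\h^*$ and the Dunkl operators
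$$y=t\partial_y+\sum_H\langle y,\alpha_H\rangle\alpha_H^{-1}a_H,\qquad y\in\h.$$
It is graded by $\deg\h^*=1$, $\deg\h=-1$. The Euler element $\mathsf{eu}=\sum x_iy_i-\sum a_H$ acts on the lowest degree part of the Verma module $\Delta(\tau)$ by $-c_\tau(k)$, where $c_\tau$ is a linear function with integer coefficients.

A {\it label} is a pair $a=(\tau,j)\in\operatorname{Irr}(W)\times\Z$. Set
$$\ell_a(t,k)=tj-c_\tau(k).$$
The hyperplanes $\ell_a=\ell_b$ cut $\R_{>0}\times\R^r$ into open cones called {\it alcoves}. An alcove $C$ orders the labels: $c<a$ if $\ell_c>\ell_a$ on $C$. The {\it $p$-alcove} ${}^pC$ consists of all $k\in\Z^r$ such that $(p,k)\in C$ and $|\ell_a-\ell_b|(p,k)>N$ whenever $\ell_a\neq\ell_b$. Here $N$ is a constant depending only on $W$. So, as in \cite{L1}, we remove a bounded neighborhood of the walls. Finitely many $p$-alcoves cover all of $\F_p^r$ except for a proportion $O(1/p)$.

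Let $\F=\overline{\F}_p$. For $k\in\Z^r$ we write $H_k$ for $H_{1,k}$ over $\F$. Let $\tilde\OCat_k$ be the category of finite dimensional graded $H_k$-modules on which $\mathsf{eu}-\deg$ is nilpotent. Every finite dimensional graded module is a direct sum of degree shifts of such modules.

There is a homomorphism $\tw$ from $\Z^r$ to the permutations of $\operatorname{Irr}(W)$, the KZ twist \cite[Section 7]{BC}. It preserves $c_\tau$ and $\dim\tau$. For $a=(\tau,j)$, let $\Delta_a$ be the Verma module $\Delta(\tw_k\tau)$ with lowest degree $\ell_a(p,k)$. The simple graded quotients $L_a$ of the modules $\Delta_a$ are the simple objects of $\tilde\OCat_k$. A finite interval $\I$ of labels gives a highest weight subquotient $\tilde\OCat_{k,\I}$.

\subsection{The recursion}\label{SS_rec}
We attach to each alcove $C$ a matrix $\bP^C=(\bP^C_{ca})$ over $\Z[v]$. It is unitriangular for the order of $C$ and congruent to $1$ modulo $v$. Let the bar denote $v\mapsto v^{-1}$. Such a matrix $\bP$ is recovered from $\bR=\bar\bP^{-1}\bP$ by the Kazhdan--Lusztig algorithm.

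(a) Suppose that $(1,0)$ lies in the closure of $C$. Let $\h^{(p)}$ be the Galois conjugate of $\h$ with character $w\mapsto\operatorname{tr}_\h(w^p)$. For $a=(\tau,j)$ and $c=(\tau',j')$ put
$$\bP^C_{ca}=[S^{j'-j}(\h^{(p)*})\otimes\tau:\tau']\,v^{j'-j}.$$

(b) Suppose that $C$ and $C'$ share a wall. Let $\bQ$ be the block diagonal part of $\bP^C$ formed by the entries with $\ell_c=\ell_a$ on the wall. Join $c$ and $a$ if $\bQ_{ca}\neq0$, and let $\nu_a$ be the largest degree of an entry of $\bQ$ in the connected component of $a$. Put $\bX=\bQ^{-1}\bar\bQ$, $v^\nu=\operatorname{diag}(v^{\nu_a})$ and
\begin{equation}\label{eq:rec}
\bR^{C'}=v^{-\nu}\,\bar\bX^{T}\,\bR^C\,\bX\,v^{\nu}.
\end{equation}

These rules depend on $p$ only through its residue modulo $|W|$.

\subsection{Main result}
A positively graded highest weight category is {\it standard Koszul} if its standard objects have linear projective resolutions and its costandard objects have linear injective ones. Such a category is Koszul \cite{ADL}.

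\begin{Thm}\label{Thm:main}
Let $W$ be any complex reflection group. The rules (a),(b) define a matrix $\bP^C$ for every alcove $C$, and it does not depend on the sequence of walls crossed. For $p\gg0$, depending only on $W$ and $C$, and for all $k\in{}^pC$, the following hold.
\begin{enumerate}
\item For every finite interval $\I$, the category $\tilde\OCat_{k,\I}$ is standard Koszul.
\item In this category $\sum_d[\operatorname{rad}^d\Delta_a/\operatorname{rad}^{d+1}\Delta_a:L_c]\,v^d=\bP^C_{ca}$.
\item Let $(m_{ca})$ be the inverse of $\bP^C(1)$. Its columns are finite, and
$$\operatorname{ch}L_a=\sum_cm_{ca}\operatorname{ch}\Delta_c,\qquad
\dim L_a=\frac{(-1)^n}{n!}\sum_{c=(\tau,j)}m_{ca}\dim\tau\cdot\ell_c(p,k)^n.$$
\end{enumerate}
\end{Thm}

\begin{Ex}
Let $W=S_3$ and $n=2$. For $0<k<p/3$ the simple modules with lowest weights $\mathrm{triv},\h,\mathrm{sgn}$ have dimensions
$$(p-3k)^2,\qquad 2p^2-9k^2,\qquad (p+3k)^2.$$
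For $p/3<k<p/2$ the recursion gives
$$3p(p-2k),\qquad 24kp-18k^2-2p^2,\qquad (3k-p)^2.$$
\end{Ex}

\subsection{Hodge theory and wall-crossing}
The theorem follows from two results that do not involve Cherednik algebras. Theorem \ref{Thm:HR} derives Hodge--Riemann relations for a deformed highest weight algebra from a vanishing condition and a signature condition. Theorem \ref{Thm:WC} shows that both conditions survive wall-crossing. They are evident near $k=0$, where the category is governed by a skew group ring.

For $W=S_n$ our categories are, after passing to the spherical subalgebra, those attached to the Hilbert scheme in \cite{L1}. We do not prove Losev's conjecture for an arbitrary symplectic resolution: in that generality we know no alcove to start from.

\subsection{Earlier work}
The expectation that canonical bases govern modular simple modules goes back to Lusztig and, for symplectic resolutions, to Bezrukavnikov and Okounkov; see \cite{BM,H}. For $S_n$ and $G(m,1,n)$ one can use Hilbert schemes and Coulomb branches \cite{BFG,Z,We}. Most complex reflection groups have neither model. Particular modules were computed in \cite{BaC,DS}, but we know of no earlier formula valid for all $W$.

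Our treatment of walls in characteristic $p$ follows \cite{L1} and uses the bimodules of \cite{L2}. The Hodge--Riemann relations below are modelled on \cite{Wi}. Factoring the Lefschetz operator through a boundary is the method of \cite{K,EW}. The eigenvalue argument in Section \ref{SS_HR_proof} is inspired by the Bochner method of \cite{SvH}. The calculus of signatures is Vogan's \cite{V}, and the projectors in Step 4 of Section \ref{SS_WC_proof} are in the spirit of \cite{EH}.

\section{Preliminaries on highest weight algebras}
\subsection{Conventions}
Sections 2--4 use a grading unrelated to $\deg$. We call it the {\it weight}. The shift $\langle j\rangle$ raises weights by $j$ and multiplies graded ranks by $v^j$. A class of cohomological degree $q$ and weight $m$ has {\it Koszul degree} $q+m$. We write $M\geqslant0$ if the cohomology of $M$ lies in nonnegative Koszul degrees. We write $\{\alpha\}$ for any shift $[-q]\langle m\rangle$ with $q+m=\alpha$. Finally, $i=\sqrt{-1}$.

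\subsection{Hermitian algebras}
Let $\param$ be a real vector space and $S=\C[\param]$, with $\param^*$ in weight $2$. Let $\ell_a\in\param^*$ be indexed by a finite set $\I$. A point $\kappa\in\param$ is {\it generic} if $\ell_a(\kappa)\ne\ell_b(\kappa)$ whenever $\ell_a\neq\ell_b$. An open convex cone $C$ of generic points orders $\I$ as in the introduction.

\begin{defi}
A {\it Hermitian algebra} for $C$ is a graded $S$-algebra $\Lambda$, free of finite rank, with the following structure.
\begin{itemize}
\item We have $1=\sum_{a\in\I}e_a$ with orthogonal idempotents of weight $0$. The fiber $\uL$ at $0\in\param$ is basic, and the $e_a$ are primitive in it.
\item $\Lambda$ is split quasi-hereditary \cite[Section 4]{R} for the order of $C$. We denote the standard modules by $\Delta_a$.
\item $\sigma$ is a graded antilinear anti-involution fixing $\param^*$ and all $e_a$.
\item $z=\sigma(z)$ is a central element of weight $2$ acting on $\Delta_a$ by $\ell_a$.
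\item $\lambda:\I\to\Z$ is a function such that all weights of $e_c\Delta_a$ are congruent to $\lambda_a-\lambda_c$ modulo $2$.
\end{itemize}
\end{defi}

We write $M^\sigma$ for a module with the side changed by $\sigma$, and $M^\vee=\RHom_S(M,S)^\sigma$. The algebra $\Lambda$ has a chain of ideals with subquotients $\Delta_a\otimes_S\Delta_a^\sigma$, and $\Delta_c^\sigma\otimes^L_\Lambda\Delta_a=\delta_{ca}S$. Each interval of $\I$ gives a subquotient Hermitian algebra, with the same Ext's between standard modules.

There is a unique invariant Hermitian form $G_a$ on $\Delta_a$ with $G_a(e_a,e_a)=1$. It is nondegenerate at a generic $\kappa$, because $z$ separates $a$ from all $c<a$. Let $s(\kappa)_{ca}$ be its signature on $e_c\Delta_a$, and let $\bP_{ca}$ be the graded rank of $e_c\Delta_a$. Put $\bR=\bar\bP^{-1}\bP$. For a matrix $Y$ over $\Z[v^{\pm1}]$ set
$$\sg_\lambda(Y)_{ca}=i^{\lambda_a-\lambda_c}Y_{ca}(-i).$$
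The map $\sg_\lambda$ is multiplicative. By homogeneity and parity,
\begin{equation}\label{eq:parity}
s(-\kappa)_{ca}=(-1)^{\lambda_a-\lambda_c}s(\kappa)_{ca},\qquad
\sg_\lambda(\bar\bP)_{ca}=(-1)^{\lambda_a-\lambda_c}\sg_\lambda(\bP)_{ca}.
\end{equation}

\subsection{Signatures}
Let $E$ be a projective module with a unimodular Hermitian form, defined over a localization of $\Lambda$. Let $s(E;\kappa)$ be the row of signatures of the spaces $E^\sigma\otimes_\Lambda\Delta_a$ at $\kappa$. The rows of $s(\kappa)$ are the $s(\Lambda e_c;\kappa)$.

\begin{Lem}\label{Lem:sign}
Let $\kappa,\kappa'$ be generic. There is a unitriangular matrix $M$ such that $s(E;\kappa')=s(E;\kappa)M$ for all $E$ defined along the segment $[\kappa,\kappa']$. If $\kappa_0$ is the only non-generic point of the segment, then $M_{ba}=0$ unless $\ell_a(\kappa_0)=\ell_b(\kappa_0)$.
\end{Lem}
\begin{proof}
It suffices to treat one non-generic point $\kappa_0$. The Witt group of Hermitian modules over the fiber of $\Lambda$ at $\kappa_0$ has a basis given by the heads $L_b$ of the $\Delta_b$. The Jantzen layers $\operatorname{gr}^j\Delta_a$ along the segment are Hermitian modules. Write
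$$\sum_j(\pm1)^j[\operatorname{gr}^j\Delta_a]=\sum_bw^\pm_{ba}[L_b].$$
The matrices $w^\pm$ are unitriangular, and they have the stated vanishing property because of $z$. Let $s^0$ be the row of signatures of the $E^\sigma\otimes L_b$. Then the signature rows of $E$ on the two sides of $\kappa_0$ are $s^0w^+$ and $s^0w^-$.
\end{proof}

\section{Hodge--Riemann relations}
\subsection{Main result}
Let $\Lambda$ be a Hermitian algebra for $C$, and let $\kappa\in C$. Consider three conditions.
\begin{itemize}
\item[(V)] $\RHom_{\uL}(\Delta_c,\Delta_a)\geqslant0$ for all $a,c$.
\item[(S)] Put $\delta=s(\kappa)-\sg_\lambda(\bP)$. If $\lambda_a-\lambda_c$ is odd and $\delta_{cb}=0$ for all $b<a$, then $\delta_{ca}=0$.
\item[(HR)] Restrict $\Lambda$ to the line through $\kappa$, with a coordinate $\hbar$ positive at $\kappa$. Then each $e_c\Delta_a$ has a homogeneous orthogonal basis in which a vector $x$ of weight $d$ satisfies $G_a(x,x)=i^{\lambda_a-\lambda_c-d}\hbar^d$.
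\end{itemize}
Conditions (V) and (S) do not depend on $\kappa\in C$. Condition (HR) implies $\delta=0$. It also implies $d\geqslant0$, and $d>0$ for $c\ne a$ because $\uL$ is basic. So under (HR) the algebra $\Lambda$ is {\it positively graded}: its weights are nonnegative, and its weight $0$ part is $\bigoplus\C e_a$.

\begin{Thm}\label{Thm:HR}
Conditions (V) and (S) imply (HR) for all $\kappa\in C$, and they imply that $\uL$ is standard Koszul.
\end{Thm}

We call $\Lambda$ a {\it Hodge algebra} if (V) and (S) hold. In the rest of this section we work over $\C[\hbar]$. By the graded Nakayama lemma, (V) gives $\RHom_\Lambda(\Delta_c,\Delta_a)\geqslant0$.

\subsection{Two technical lemmas}
\begin{Lem}\label{Lem:linear}
If $\Lambda$ is positively graded and satisfies (V), then each $\Delta_c$ has a linear projective resolution.
\end{Lem}
\begin{proof}
We may work over $\uL$. By positivity, $\RHom(\Delta_c,L_b)$ lies in Koszul degrees $\leqslant0$. The radical of $\Delta_b$ is filtered by modules $L_{b'}\langle j\rangle$ with $b'<b$ and $j\geqslant1$. So (V) and induction on $b$ give $\RHom(\Delta_c,L_b)\geqslant0$.
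\end{proof}

Fix $c$. In the situation of the lemma, $\RHom(\Delta_c,M)$ is computed by a complex
$$K^j(M)=\bigoplus_bU^j_b\otimes e_bM,$$
whose differential $d$ is a matrix with entries of weight $1$ in $\Lambda$. Here $U^0=U_c^0=\C$, and for $j>0$ only labels $b>c$ occur. We put $U^j_b$ in weight $0$. A cocycle of weight $m$ in $K^j(M)$ then represents an Ext class of Koszul degree $m$.

\begin{Lem}\label{Lem:homotopy}
Assume (V) and (HR). Then there are Hermitian forms on the spaces $U^j_b$, definite of sign $i^{\lambda_b-\lambda_c-j}$, for which the adjoint matrix $d^*$ satisfies $dd^*+d^*d=\ell_c-z$.
\end{Lem}
\begin{proof}
Choose bases and let $\dagger$ be the $\sigma$-transpose. We construct the Gram matrices $D_j$ inductively, starting from $D_0=1$. Given $D_0,\ldots,D_j$, put
$$\Xi=D_j(\ell_c-z-dd^*).$$
This is a Hermitian matrix of weight $2$. The identity on $K^{j-1}$ gives $\Xi d=0$. We must write $\Xi=d^\dagger D_{j+1}d$.

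For $b>c$ the complex $(K^\bullet(\Delta_b),d^\dagger)$ computes $\Delta_c^\sigma\otimes^L\Delta_b$, so it is exact. Let $Z_b\subset K^j(\Delta_b)$ be its module of cycles. Exactness shows that $Z_b$ lies in weights $\geqslant1$, and that $d^\dagger$ maps $U^{j+1}_b$ isomorphically onto its weight $1$ part $Z_{b,1}$.

Go through the labels $b$ in increasing order. Suppose that, after subtracting the terms already found, $\Xi$ has entries in the ideal of the chain with top subquotient $\Delta_b\otimes\Delta_b^\sigma$. Its image there is zero unless $b>c$, since $\ell_c-z$ kills $\Delta_c$. For $b>c$ the image lies in $Z_b\otimes Z_b^\sigma$ and has weight $2$. So it equals $d^\dagger D_{j+1,b}d$ for a unique Hermitian form $D_{j+1,b}$ on $U^{j+1}_b$. This constructs $D_{j+1}$.

We find the sign of $D_{j+1,b}$ by induction on $b$. Put $\epsilon=i^{\lambda_b-\lambda_c-j-1}$ and take $0\ne y\in D_j^{-1}Z_{b,1}$. Then $d^*y=0$, so
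$$(\ell_c-\ell_b)\,G_b(y,D_jy)=\sum_{b'\leqslant b}G_b(dy,D_{j+1,b'}dy).$$
By (HR) the left side is nonzero of sign $\epsilon$. For $b'<b$ the corresponding components of $dy$ lie in the weight $2$ part of $e_{b'}\Delta_b$, and $e_{b'}\Delta_b$ has no weight $0$ part. So these terms are zero or of sign $-\epsilon$. Hence the term $b'=b$ is nonzero of sign $\epsilon$. Since $\dim Z_{b,1}=\dim U_b^{j+1}$, the form $\epsilon D_{j+1,b}$ is positive definite.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:HR}}\label{SS_HR_proof}
The last claim follows from (HR), Lemma \ref{Lem:linear} and duality. We prove (HR) for $e_c\Delta_a$, $c<a$, assuming it for all other pairs in the interval $[c,a]$. Replace $\I$ by this interval. Both lemmas apply to the algebra $\Lambda/\Lambda e_a\Lambda$, and we use its complex $K^\bullet$.

{\it Step 1}. Let $\nabla_a\subset\Delta_a[\hbar^{-1}]$ be the lattice dual to $\Delta_a$, and put $\mathcal N=\nabla_a/\Delta_a$. This is a finite dimensional module killed by $e_a$. It has the nondegenerate invariant form $\langle x,y\rangle=\operatorname{Res}_{\hbar=0}G_a(x,y)$. Call the weight plus $1$ the {\it level}. The form pairs opposite levels.

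For $q\geqslant0$, a vector of level $-q$ is {\it primitive} if it is killed by $\hbar^{q+1}$. For $c<b<a$, condition (HR) says that $e_b\mathcal N$ has a Lefschetz decomposition, and that $\langle x,\hbar^qx\rangle$ is definite of sign $i^{\lambda_a-\lambda_b-q-1}$ on primitive vectors of level $-q$.

Write $K^j=K^j(\mathcal N)$, with the forms of Lemma \ref{Lem:homotopy}. For $j\geqslant1$ the space $K^j$ has a Lefschetz decomposition, with sign $i^{\lambda_a-\lambda_c-j-q-1}$ on primitive vectors of level $-q$. The maps $d,d^*$ raise the level by $1$, and
$$dd^*+d^*d=\ell\hbar,\qquad\text{where }\ell\hbar=\ell_c-\ell_a\text{ and }\ell>0.$$
Since $\RHom(\Delta_c,\nabla_a)=0$, the complex $K^\bullet$ computes $\RHom_\Lambda(\Delta_c,\Delta_a)[1]$. By (V), it is exact in all negative levels.

{\it Step 2}. Fix $q\geqslant1$ and put $\eta=i^{\lambda_a-\lambda_c-q-1}$. We claim that
$$\Omega(x,x')=\eta\langle x,\hbar^qx'\rangle$$
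is positive definite on the space $\Pi$ of primitive vectors of level $-q$ in $K^0=e_c\mathcal N$.

For $x\in\Pi$, the vector $dx$ is killed by $\hbar^{q+1}$. So $dx=\pi_0x+\hbar\,\pi x$, where $\pi_0x$ and $\pi x$ are primitive of levels $1-q$ and $-1-q$. Let $(\cdot,\cdot)$ be the positive definite forms on primitive vectors of $K^1,K^2$ obtained by correcting the signs. From $d^*d=\ell\hbar$ on $K^0$ we get
\begin{equation}\label{eq:B1}
\ell\,\Omega(x,x')=(\pi_0x,\pi_0x')-(\pi x,\pi x').
\end{equation}
Put $y=\pi x$, so that $\hbar^{q+1}y=\hbar^qdx$. Applying $d$ and $d^*$, we see that $dy$ is primitive and that $d^*y\in\Pi$. Adjointness and the identity $dd^*=\ell\hbar-d^*d$ on $K^1$ give
\begin{equation}\label{eq:B2}
\Omega(d^*y,x')=-(y,\pi x'),\qquad \Omega(d^*y,d^*y)=|dy|^2-\ell|y|^2.
\end{equation}

The form $|\pi_0x|^2+|\pi x|^2$ is positive definite on $\Pi$, as $d$ is injective in level $-q$. So $\Pi$ has a basis orthogonal for both summands. If the claim fails, some basis vector $x$ has $y=\pi x\neq0$ and
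$$\ell\,\Omega(x,\cdot)=-\mu\,(y,\pi\,\cdot)\qquad\text{with }0\leqslant\mu\leqslant1.$$
Evaluating at $d^*y$ and using \eqref{eq:B2}, we obtain
$$-\ell|y|^2=\mu\,(|dy|^2-\ell|y|^2).$$
Hence $\mu=1$ and $dy=0$. By exactness, $y=dx''$ for some $x''$. Then $|y|^2=-\eta\langle x'',\hbar^{q+1}d^*y\rangle=0$, a contradiction.

{\it Step 3}. By Step 2, $\hbar^q$ is injective on level $-q$ of $e_c\mathcal N$. Opposite levels have equal dimensions, so $e_c\mathcal N$ has a Lefschetz decomposition. Since $\uL$ is basic, $e_c\Delta_a\subset\hbar\, e_c\nabla_a$. So an orthogonal basis of primitive vectors lifts to a homogeneous basis of $e_c\nabla_a$. The values of $G_a$ on this basis are multiples of negative powers of $\hbar$, so they are determined by $\langle\cdot,\cdot\rangle$. In particular, the basis is orthogonal.

After rescaling, the dual basis of $e_c\Delta_a$ satisfies (HR), except possibly for the signs of the vectors of weight $1$, which correspond to $q=0$. Such vectors occur only when $\lambda_a-\lambda_c$ is odd. The number of wrong signs is $|\delta_{ca}|/2$, which is zero by (S). \qed

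\section{Wall-crossing}
\subsection{Main result}
Let $\Lambda$ be a Hodge algebra for $C$. Let $C'$ be a cone sharing with $C$ a facet in the hyperplane $u=0$, where $u\in\param^*$ is positive on $C$. A {\it stratum} $\xi\subset\I$ is a class of labels whose functions $\ell_a$ agree on this hyperplane. Strata are intervals, and passing to $C'$ reverses the order inside each of them.

Let $O_\xi$ be the subquotient algebra of $\xi$, and let $\Delta_\xi:D^b(O_\xi)\to D^b(\Lambda)$ be the full embedding taking standard modules to standard modules. The letters $P_a,I_a,T_a,\nabla_a$ will denote the indecomposable projective, injective, tilting and costandard $O_\xi$-modules. We impose four conditions on the ungraded fibers at $0\in\param$.
\begin{itemize}
\item[(W1)] The functors $\Delta_\xi$ are exact.
\item[(W2)] Each $\xi$ has a total order $\prec$ and a permutation $b\mapsto b^*$ with the following property. The minimal projective resolution of $T_{b^*}$ contains $P_b$ once, and otherwise only modules $P_{b'}$ with $b'\prec b$.
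\item[(W3)] There is a set of labels, called {\it big}, such that $P_b$ is injective for big $b$ and only big labels occur in the socles of standard $O_\xi$-modules. Moreover, for $e=\sum_{b\text{ big}}e_b$, the bimodule $\uL e\otimes_{e\uL e}e\uL$ defines an autoequivalence of $D^b(\uL)$ sending each $\Delta_\xi(P_a)$ to $\Delta_\xi(I_a)$.
\item[(W4)] There are a basic algebra $\uL'$, quasi-hereditary for $C'$, and an equivalence $D^b(\uL')\to D^b(\uL)$ sending the standard module with label $a$ to $\Delta_\xi(\nabla_a)$.
\end{itemize}
Thus $\uL'$ is a partial Ringel dual of $\uL$. Define $\bQ,\bX,\nu$ from $\bP$ as in Section \ref{SS_rec}.

\begin{Thm}\label{Thm:WC}
Under (W1)--(W4), $\uL'$ is the fiber of a Hodge algebra $\Lambda'$ for $C'$, and $\bR'=v^{-\nu}\bar\bX^T\bR\bX v^\nu$.
\end{Thm}

\subsection{Proof of Theorem \ref{Thm:WC}}\label{SS_WC_proof}
Choose $\kappa_+\in C$ and $\kappa_-\in C'$ near a general point of the facet. Each $O_\xi$ is a Hodge algebra, and $O_\xi[u^{-1}]$ is a product of matrix algebras over $S[u^{-1}]$. So its signatures depend only on the sign of $u$. Note that $[\nabla_a]=\sum_b\bX_{ba}[\Delta_b]$.

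{\it Step 1: Ringel duals of the strata}. Let $O=O_\xi$ and $O'=\End(\bigoplus T_a)^{op}$. Let $\bQ'_{ca}$ be the graded rank of $\Hom(T_c,\nabla_a)$. Then
$$[T_c]=\sum_a\bQ'_{ca}[\nabla_a]=\sum_a\bar\bQ'_{ca}[\Delta_a],\qquad\text{so}\qquad\bar\bQ'=\bQ'\bX^T.$$
The self-dual module $T_c$ has a unimodular Hermitian form extending $G_c$. Taking adjoints gives an anti-involution $\sigma''$ of $O'$. It makes $O'$ a Hermitian algebra for the cone $u<0$, with parity function $-\lambda$. Condition (V) for $O'$ follows from that for $O$ by applying $\vee$.

Let $s''$ be the signature matrix of $O'$ for $u<0$. There the signature of $e_bT_c$ is $\sum_as''_{ca}\sg_\lambda(\bar\bQ)_{ba}$. If we replace $s''$ by $\sg_{-\lambda}(\bQ')$, this sum becomes $i^{\lambda_c-\lambda_b}$ times the graded rank of $e_bT_c$ at $v=-i$. Suppose that $\lambda_c-\lambda_b$ is odd. Then $e_bT_c$ has odd weights and a unimodular form of weight $0$, so both sums vanish. Since $\bQ$ is unitriangular, this proves (S). Thus $(O',\sigma'')$ is a Hodge algebra. In particular, $O'$ is positively graded.

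{\it Step 2: the twisting bimodule}. Put $J=\Lambda e\otimes_{e\Lambda e}e\Lambda$. The autoequivalence in (W3) acts trivially on the ungraded $K_0$, so the fiber of $J$ at $0$ has dimension $\dim\uL$. At a generic point $J$ coincides with $\Lambda$, since $e\Delta_a\ne0$ for all $a$. So $J$ is free over $S$, and multiplication identifies it with the $\sigma$-stable ideal $\Lambda e\Lambda$.

By the Nakayama lemma, $J\otimes^L_\Lambda\bullet$ is an autoequivalence, and it restricts to an autoequivalence $\mathsf S$ of each $D^b(O_\xi)$. We have $\mathsf SP_a\cong I_a\langle2\nu'_a\rangle$ for some integers $\nu'_a$; the shift is even by parity. The function $\nu'$ is constant on blocks of $O_\xi$, because $\Hom(P_a,P_b)$ and $\Hom(I_a,I_b)$ have the same graded rank.

For big $b$ the map $\mathsf SP_b\to P_b$ is an isomorphism, since $Je_b=\Lambda e_b$. These $P_b$ generate after inverting $u$, so $J[u^{-1}]=\Lambda[u^{-1}]$. Also $P_b\cong T_x\langle\nu'_b\rangle$ for some label $x$, whence $\bQ_{ba}=v^{\nu'_b}\bar\bQ'_{xa}$. The largest degree in the row $b$ of $\bQ$ is therefore $\nu'_b$. The top weight part of the fiber of a standard module lies in its socle, so it involves only big labels. Hence $\nu'=\nu$.

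{\it Step 3: the algebra $\Lambda'$}. Put $\Delta'_a=\Delta_\xi(\nabla_a)\langle\nu_a\rangle$. The indecomposable projectives of $\uL'$ are obtained from the standard modules by universal extensions, so their images in $D^b(\uL)$ are graded. They form a tilting object, and hence lift uniquely to graded objects $E_a$ over $\Lambda$, filtered by the $\Delta'_b$. We normalize them so that $E_a\to\Delta'_a$ has weight $0$.

Set $\Lambda'=\End(\bigoplus E_a)^{op}$. It is split quasi-hereditary with standard modules $\Delta'_a$. It inherits $z$, and $\lambda'=\lambda+\nu$ is a parity function for it. Its stratum algebras are the algebras $O'$ of Step 1.

Consider the involutive duality $\mathbb DM=\RHom_\Lambda(M,J)^\sigma$ and the pairing
$$(M\,|\,M')=\RHom(\mathbb DM,M')=M^\sigma\otimes^LJ^{-1}\otimes^LM'.$$
Different strata are orthogonal for this pairing. On one stratum, $\mathsf S$ is the Nakayama functor composed with $\langle2\nu\rangle$ and with an exact autoequivalence fixing the simples. So the corresponding duality of $D^b(O_\xi)$ takes $\nabla_c\langle\nu_c\rangle$ to $\Delta_c\langle\nu_c\rangle$. Therefore $(\Delta'_c\,|\,\Delta'_a)=\delta_{ca}S$, and $(M\,|\,\Delta'_a)$ is the multiplicity complex of $\Delta'_a$ in $M$.

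It follows that $M$ corresponds to a projective $\Lambda'$-module exactly when all $(M\,|\,\Delta'_a)$ and all $\RHom(M,\Delta'_a)$ are free $S$-modules in cohomological degree $0$. The duality $\mathbb D$ swaps these two conditions. Comparing lowest labels, we get $\mathbb DE_c\cong E_c$. We can choose this isomorphism to be Hermitian, because the weight $0$ endomorphisms of $E_c$ form a local ring. Taking adjoints gives an anti-involution $\sigma'$, and $\Lambda'$ becomes a Hermitian algebra.

On rows of coordinates in the basis $[\Delta_a]$, the duality $\RHom(\bullet,\Lambda)^\sigma$ acts by $f\mapsto\bar f\bR$. The functor $J\otimes^L\bullet$ acts by $f\mapsto f\bX\bX^Tv^{2\nu}$. The coordinate rows of the $E_c$ form the matrix $\bP'v^\nu\bX^T$. Self-duality now reads
$$\bP'v^\nu\bX^T=\bar\bP'v^{-\nu}\bar\bX^T\bR\bX\bX^Tv^{2\nu}.$$
Since $v^\nu$ commutes with $\bX$, this is the stated formula for $\bR'$.

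After inverting $u$ we have $\Delta'_a=\Delta_a\langle\nu_a\rangle$. So $E_c[u^{-1}]$ is standardly filtered and has no higher Ext's to standard modules. It is thus a projective $\Lambda[u^{-1}]$-module, with a unimodular Hermitian form. The induced form on $\bigoplus_cE_c^\sigma\otimes\Delta_a$ is $\sigma'$-invariant. It therefore equals $G'_a$ times a unit of $S[u^{-1}]$ of weight $-2\nu_a$. We rescale the form on $E_a$ so that this unit is $(-u)^{-\nu_a}$. Then
\begin{equation}\label{eq:same}
s'(\kappa)_{ca}=s(E_c;\kappa)_a\qquad\text{whenever }u(\kappa)<0.
\end{equation}

{\it Step 4: condition (V)}. In this step we work with the fibers at $0$, in unbounded derived categories of graded modules. Fix $b\in\xi$. Let $\mathcal T$ be the triangulated subcategory generated by the shifts of the $P_{b'}$ with $b'\prec b$. By (W2), it is also generated by the corresponding tilting modules. So it is stable under $\vee$, and hence is generated by the $I_{b'}$, $b'\prec b$, as well. Thus it is stable under $\mathsf S$ and under $\mathsf S^\vee=\vee\circ\mathsf S\circ\vee$.

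Modulo $\mathcal T$ we have $T_{b^*}\cong P_b\{-g_b\}$ for some $g_b$. By duality, $T_{b^*}\cong I_b\{g_b\}$. Let $\tilde P_b,\tilde T_b$ be the projections of $P_b,T_{b^*}$ to the right orthogonal of $\mathcal T$, and put $\alpha_b=\nu_b-g_b$. Then
\begin{equation}\label{eq:eigen}
\tilde T_b\cong\tilde P_b\{-g_b\},\qquad\mathsf S\tilde P_b\cong\tilde P_b\{2\alpha_b\},\qquad\mathsf S^\vee\tilde P_b\cong\tilde P_b\{-2\alpha_b\}.
\end{equation}
Explicitly, $\tilde P_b$ is the cone of $Of\otimes^L_{fOf}fP_b\to P_b$, where $f=\sum_{b'\prec b}e_{b'}$. As $O$ is positively graded, the source is built from objects $P_{b'}\{j\}$ with $b'\prec b$ and $j\geqslant1$. As $O'$ is positively graded, $\tilde T_b$ has the same description in terms of tilting modules.

For two strata $\xi,\xi'$ put
$$\Psi(M,M')=\RHom(\Delta_\xi(M^\vee),\Delta_{\xi'}(M')).$$
On perfect complexes this functor is given by tensoring with a complex of bimodules. We extend it to all complexes by that formula. Since $J\otimes^L\bullet$ is an equivalence, $\Psi(\mathsf S^\vee M,\mathsf SM')\cong\Psi(M,M')$.

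Each $T_a=T_a^\vee$ is filtered by modules $\Delta\langle-j\rangle$, and each $P_a$ by modules $\Delta\langle j\rangle$, with $j\geqslant0$. So (V) for $\Lambda$ gives $\Psi(T_a,P_{a'})\geqslant0$. Hence
$$Z:=\Psi(\tilde T_b,\tilde P_{b'})\geqslant0\qquad\text{for all }b\in\xi,\ b'\in\xi'.$$
By \eqref{eq:eigen}, $Z\cong Z\{2\alpha_{b'}-2\alpha_b\}$. So either $Z=0$ or $\alpha_b=\alpha_{b'}$. In both cases
$$\Psi(\tilde P_b\langle-\nu_b\rangle,\tilde T_{b'}\langle\nu_{b'}\rangle)\cong Z\{\alpha_{b'}-\alpha_b\}\geqslant0.$$
By induction on $\prec$, the same inequality holds for the projective and tilting modules themselves. Finally, by positivity of $O$ and $O'$, the module $\Delta_c$ is built from objects $P\{j\}$, and $\nabla_a$ from objects $T\{j\}$, with $j\geqslant0$. Therefore
$$\RHom(\Delta'_c,\Delta'_a)=\Psi(\Delta_c\langle-\nu_c\rangle,\nabla_a\langle\nu_a\rangle)\geqslant0.$$

{\it Step 5: (HR) holds for $(O',\sigma')$}. Restrict to the line through $-\kappa_+$ and put $\hbar=-u$. Conjugate $\sigma''$ by $\sum(-1)^{\lambda_a}e_a$. Then its forms $G''_a$ satisfy (HR) with the function $\lambda$, or equivalently with $\lambda'$. We must compare $\sigma'$ with $\sigma''$.

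Let $b$ be big and $P_b=T_x\langle\nu_b\rangle$. The module $\Lambda e_b$ is self-dual for $\mathbb D$. By (W1) and the criterion in Step 3, it is isomorphic to $E_x$. Its form is a real multiple of the standard one. For $a\in\xi$ we get $e_x\Delta'_a=e_b\nabla_a\langle\nu_a\rangle$.

If $w\in e_b\Delta_a$ is a basis vector of weight $d$ as in (HR), then $u^{-d}w$ is a basis vector of $e_x\Delta'_a$ of weight $d'=\nu_a-d$. Moreover,
$$\hbar^{\nu_a}G_a(u^{-d}w,u^{-d}w)=i^{\lambda'_a-\lambda_b-d'}\hbar^{d'}.$$
The remaining real constant is fixed by the case $a=x$. So $G'_a$ satisfies (HR) on $e'\Delta'_a$, where $e'\in O'$ is the sum of these idempotents $e_x$.

The graded automorphism $\theta=\sigma''\sigma'$ of $O'$ acts on the standard modules, and $G'_a=G''_a(\theta\,\cdot,\cdot)$. Consider the weight $d$ part of $e'\Delta_a'$ modulo $\hbar$, identified with the orthogonal complement of the multiples of $\hbar$. On each of its $e_x$-components the two forms are definite of the same sign. So $\theta$ has positive eigenvalues on all $e'\Delta'_a$, and hence on $e'O'e'$.

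Let $\theta_1$ be the automorphism of $O'$ acting by $\mu/|\mu|$ on the generalized $\mu$-eigenspace of $\theta$. It is trivial on $e'O'e'$. So it acts on $e'O'e_c\cong eT_c$ by a module automorphism of weight $0$. The functor $M\mapsto eM$ is fully faithful on tilting $O$-modules, because it is an equivalence for $\hbar\ne0$ and, by (W3), is faithful on them at $\hbar=0$. Hence $\theta_1$ is a scalar on $e'O'e_c$. This scalar is $1$, as we see on the quotient $e'\Delta'_c\neq0$. By faithfulness, $\theta_1=1$.

Thus all eigenvalues of $\theta$ are positive. The segment from $G''_a$ to $G'_a$ consists of forms that are nondegenerate on every weight space of every $e_c\Delta_a'$. So the two forms have the same signatures on these spaces, and Gram--Schmidt gives (HR) for $G'_a$.

{\it Step 6: condition (S)}. We know that $s(\kappa_+)=\sg_\lambda(\bP)$ and $s(-\kappa_+)=\sg_\lambda(\bar\bP)$. The matrix of Lemma \ref{Lem:sign} for $[\kappa_+,\kappa_-]$ is block diagonal, so it can be read off from the strata. It equals $\sg_\lambda(\bQ^{-1}\bar\bQ)$. Hence $s(\kappa_-)=\sg_\lambda(\bP\bX)$.

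The matrix for $[-\kappa_+,\kappa_-]$ is then $\sg_\lambda(\bR\bX)$. This segment lies in $u<0$, so \eqref{eq:same} gives
$$s'(\kappa_-)=s'(-\kappa_+)\sg_\lambda(\bR\bX).$$
Next apply Lemma \ref{Lem:sign} to $\Lambda'$ and $[-\kappa_-,-\kappa_+]$. By Step 5 its matrix is $\sg_\lambda(\bar\bQ'^{-1}\bQ')=\sg_\lambda(\bar\bX^T)$. Altogether,
$$s'(\kappa_-)=s'(-\kappa_-)\sg_\lambda(\bar\bX^T\bR\bX)=s'(-\kappa_-)\sg_{\lambda'}(\bR').$$
We also have $\sg_{\lambda'}(\bP')=\sg_{\lambda'}(\bar\bP')\sg_{\lambda'}(\bR')$. Subtract the two identities and use \eqref{eq:parity}. Since $\bR'$ is unitriangular for $C'$, the vanishing of $\delta'_{cb}$ for all $b<a$ implies
$$\delta'_{ca}=(-1)^{\lambda'_a-\lambda'_c}\delta'_{ca}.$$
This is (S). \qed

\section{Reduction to characteristic $p$}
Fix the residue of $p$ modulo $|W|$, and for each $p$ fix a homomorphism $\overline\Z\to\F$. Anything defined over $\overline\Q$ then has a reduction to $\F$ for $p\gg0$.

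We will also spread out finite collections of modules, Harish-Chandra bimodules and quasi-isomorphisms given at a complex parameter $k^0$. By generic freeness, they are defined and flat over a finitely generated subring of $\C$. So for $p\gg0$ they specialize to the $\F$-points of a fixed dense open subset of the Zariski closure of $k^0$ over $\Q$. Harish-Chandra bimodules are graded by $\operatorname{ad}\mathsf{eu}$.

\subsection{Highest weight subquotients}
For $k\in{}^pC$ and a finite interval $\I$, let $\D_\I$ be the triangulated subcategory generated by the $\Delta_a$, $a\in\I$, in the derived category of graded $H_k$-modules. The usual construction of projectives, see \cite[Section 2]{GGOR} and \cite[Section 8]{L1}, gives a module $\mathcal P\in\D_\I$ with a Verma flag and the following properties. The algebra $A_{k,\I}=\End(\mathcal P)^{op}$ is basic and quasi-hereditary. The functor $\RHom(\mathcal P,\bullet)$ is exact on modules whose labels are not above $\I$, and it induces equivalences
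$$\tilde\OCat_{k,\I}\cong A_{k,\I}\text{-mod},\qquad\D_\I\cong D^b(A_{k,\I}).$$

Call $C$ {\it good} if for every finite interval $\I$ there is a Hodge algebra $\Lambda$ for $C$, over $\param=\R\times\R^r$, such that $\uL$ is defined over $\overline\Q$ and reduces to $A_{k,\I}$ for $p\gg0$ and all $k\in{}^pC$. We will show that all alcoves are good.

\subsection{Abelian equivalences}
\begin{Lem}\label{Lem:Morita}
For a suitable $N$ and $p\gg0$, any two $k,k'\in{}^pC$ are related by a graded Morita equivalence sending each $\Delta_a$ to $\Delta_a$. The same holds for any two fixed $k,k'\in\Z^r$.
\end{Lem}
\begin{proof}
Let $\psi\in\Z^r$, and suppose that the complex categories $\OCat$ at $k^0$ and $k^0+\psi$ are semisimple. Then both algebras are simple, and a shift bimodule gives a Morita equivalence taking $\Delta(\tau)$ to $\Delta(\tw_\psi\tau)$; see \cite[Sections 6,7]{BC} and \cite[Section 3]{L2}. This applies to $k^0\in\Z^r$, which proves the second claim.

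It also applies when $k^0$ lies on no hyperplane $c_\tau-c_{\tau'}=j$ with $j\in\Z$. Let $\psi$ be a basis vector. By spreading out and Noetherian induction, the equivalence exists modulo $p\gg0$ outside finitely many of these hyperplanes. For $N$ large, two points of ${}^pC$ are joined by a lattice path avoiding them modulo $p$: take a path close to the segment.
\end{proof}

\begin{Lem}\label{Lem:base}
An alcove with $(1,0)$ in its closure is good, and its matrix $\bP$ is given by rule (a).
\end{Lem}
\begin{proof}
By Lemma \ref{Lem:Morita} we may replace $H_k$ by $H_0=D(\h)\#W$. The Azumaya algebra $D(\h)$ is split on the zero section by $\F[\h]$. Since $W\times\mathbb G_m$ is linearly reductive, the splitting extends equivariantly to the formal neighborhood of the zero section. This identifies our category with the analogous one for $\F[x^p,y^p]\#W$, matching Verma modules. The latter algebra is the reduction of $S(\h^{(p)}\oplus\h^{(p)*})\#W$.

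Now take the Cherednik algebra of $\h^{(p)}$ over $S=\C[t,k]$, formed with the elements $-a_H$. Give $x,y$ weight $1$. Let $\sigma$ invert $W$ and exchange $x$ and $y$ by means of an invariant Hermitian product. Let $\Lambda$ be the basic algebra of the subquotient $\I$ of the category of graded modules, where $\Delta_{(\tau,j)}$ is $\Delta(\tau)$ with lowest degree $j$. It is a Hermitian algebra, with $z=t\deg-\mathsf{eu}$ and $\lambda_{(\tau,j)}=-j$.

Condition (V) holds because Verma modules have linear Koszul resolutions. The module $e_c\Delta_a$ is generated in weight $\lambda_a-\lambda_c$. At $(1,0)$ its form is the Fock form, so it is positive definite near this point. Hence $\delta=0$.
\end{proof}

\subsection{Wall-crossing functors}
\begin{Prop}\label{Prop:step}
If $C$ is good and $C'$ is adjacent to $C$, then $C'$ is good and \eqref{eq:rec} holds.
\end{Prop}
\begin{proof}
{\it Step 1}. Write the wall as $\alpha(k)=\rho t$, with $\alpha$ a primitive integral form and $\rho\in\Q$. Choose $\beta\in\Z-p\rho$ and $\psi\in\ker\tw$ so that $\beta$ and $\beta+\alpha(\psi)$ are large in absolute value and have the signs of $\alpha-\rho t$ on $C$ and on $C'$, respectively. Finitely many choices serve all $p$.

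Let $k^0$ be a very general complex point of the hyperplane $\alpha=\beta$. Let $H,H'$ be the complex Cherednik algebras at $k^0,k^0+\psi$, with categories $\OCat,\OCat'$. We use the following facts.
\begin{itemize}
\item[(F1)] There are a Harish-Chandra $H$-$H'$-bimodule $\B$ and a Harish-Chandra $H'$-$H$-bimodule $\B'$, both restricting to the regular bimodule over $\h^{reg}$. Derived tensor products with them are equivalences of the derived categories of all modules. They restrict to inverse Ringel dualities between $\OCat$ and $\OCat'$, taking $\Delta(\tau)$ to $\nabla(\tau)$. See \cite[Theorem 4.1, proof of Proposition 5.3, Section 7.1]{L2}.
\item[(F2)] These Ringel dualities are perverse equivalences \cite[Lemma 2.5]{L2}.
\item[(F3)] In $\OCat$, simples of full support have injective projective covers, and only such simples occur in the socles of Verma modules. If $I$ is injective and $L$ has proper support, then $\Hom(I,L)=\Ext^1(I,L)=0$. The last statement is dual to the double centralizer property of the KZ functor. See \cite[Section 5]{GGOR} and \cite[Section 2]{L2}.
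\item[(F4)] $H$ has a smallest nonzero ideal $\m$, which annihilates the modules in $\OCat$ and the Harish-Chandra bimodules of proper support. A nonzero Harish-Chandra bimodule has nonzero tensor product with a projective generator of $\OCat$. See \cite[Sections 3,4]{L2}.
\end{itemize}

We need two consequences. First, for injective $I\in\OCat$,
\begin{equation}\label{eq:Tor}
\operatorname{Tor}^H_j(H/\m,I)=0\qquad\text{for }j=0,1.
\end{equation}
Indeed, a simple quotient of the first nonzero Tor would contradict (F3).

Second, $\mathcal J=\B\otimes^L\B'$ takes projectives to the injectives with the same labels. By \eqref{eq:Tor} and (F4), $\m H_0(\mathcal J)=H_0(\mathcal J)$. The image of $H_0(\mathcal J)$ in $(D(\h^{reg})\#W)/H$ has proper support, so it is zero. We obtain a morphism $\mathcal J\to H$. It is an isomorphism over $\h^{reg}$, so the homology of its cone is killed by $\m$.

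{\it Step 2}. Spread out these data. The number of $k\in{}^pC$ with $\alpha(k)=p\rho+\beta$ and $k'=k+\psi\in{}^pC'$ grows as $p^{r-1}$. So for $p\gg0$ the data specialize to some such $k$.

Enlarge the given interval for $C'$ to an interval $\I$ that is a union of strata. Suppose that $c_\tau-c_{\tau'}=m\alpha$ with $m\in\Z$. Then $m\rho\in\Z$ if and only if $m\beta\in\Z$. So the Verma modules of a stratum $\xi$ are, up to a common degree shift, the reductions of the Verma modules in one direct summand of $\OCat$. The reductions of the projectives in this summand have Verma flags and no higher Ext's to Verma modules. Hence $A_{k,\xi}$ is the reduction of the algebra of this summand, and $\Delta_\xi$ takes its simple, projective, injective and costandard modules to the reductions of those of $\OCat$.

This proves (W1) for $A_{k,\I}$, and (W4) follows from (F1), with the algebra $A_{k',\I}$. Let us check (W2). By (F2), Ringel duality respects filtrations by Serre subcategories and is a shifted abelian equivalence on each layer. So a tilting module has one-dimensional total Ext to one simple in the corresponding layer. It has no Ext's to the other simples in that layer or to those in deeper layers. Any order $\prec$ refining the order of the layers works.

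{\it Step 3}. Each of (W1)--(W4) is a finite collection of statements about modules over a finite dimensional algebra. For (W4), the statement is that the universal extensions of the $\Delta_\xi(\nabla_a)$ form a tilting object with the required triangularity. So each condition holds for $\uL$ if it holds for infinitely many of its reductions. In particular, $\uL$ satisfies (W1), (W2) and (W4), and $\uL'$ reduces to $A_{k',\I}$.

By (W1) and the anti-involution $\sigma$, the module $\uL$ is filtered by modules $\Delta_\xi(P_a)$. The same is then true for $\mathcal P$. So $\mathcal J\otimes^L\mathcal P$ is a module filtered by reductions of injectives of $\OCat$. Let $A=A_{k,\I}$, and let $B$ be the corresponding $A$-bimodule. It defines an autoequivalence of $D^b(A)$ sending $\Delta_\xi(P_a)$ to $\Delta_\xi(I_a)$.

Call a label big if its simple in $\OCat$ has full support. That simple is then equal to its product with $\m$, and otherwise it is killed by $\m$. Since $L_b$ is a quotient of its reduction, $b$ is big exactly when $\m L_b\ne0$. So $\mathcal J\to H$ induces an isomorphism of bimodules $eB\cong eA$. By \eqref{eq:Tor}, $\Hom_A(B,L_b)=\Ext^1_A(B,L_b)=0$ when $b$ is not big. Hence
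$$B\cong Ae\otimes_{eAe}eB\cong Ae\otimes_{eAe}eA.$$
Together with (F3), this gives (W3). Theorem \ref{Thm:WC} and Lemma \ref{Lem:Morita} finish the proof.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
By Lemma \ref{Lem:base} and Proposition \ref{Prop:step}, all alcoves are good, and the recursion has a solution along any sequence of walls. By Theorem \ref{Thm:HR}, the algebras $\uL$ are standard Koszul, and so are their reductions for $p\gg0$. Over a Koszul algebra the weight filtration of a standard module is its radical filtration. This proves (1) and (2) for $p$ large depending on $\I$. It also shows that $\bP^C$ is independent of the walls crossed.

It remains to make the bound on $p$ independent of $\I$. The equivalences used above do not depend on $\I$. Their composition identifies $\bigcup_\I\D_\I$ with the category generated by the Verma modules of $\F[x^p,y^p]\#W$, and this algebra has a weight grading. At each wall the new standard objects are built inside single strata, and we grade them as in Step 3 of Section \ref{SS_WC_proof}. So for $p\gg0$ all the algebras $A_{k,\I}$ are graded, compatibly with subintervals and with the shift $j\mapsto j+1$. For intervals of bounded length they are the graded reductions of the algebras $\uL$.

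The $p$th powers of the elements of $\F[\h]^W$ are central in $H_k$. Those of positive degree therefore kill $L_a$, and the degrees of $L_a$ lie within $O(p)$ of $\ell_a(p,k)$. The Koszul complex now shows that $\Ext^*(\Delta_c,L_a)\ne0$ only if the interval $[c,a]$ has bounded length. These Ext's can be computed in that interval, so they lie in Koszul degree $0$. The same argument applies to the Ext's from simple to costandard objects.

Thus the standard and costandard modules of every $A_{k,\I}$ have linear resolutions. Their graded multiplicity matrices are then congruent to $1$ modulo $v\Z[v]$, and so is the graded Cartan matrix. Hence the grading is positive, and (1) and (2) hold for all $\I$.

The same bound shows that the columns of $(m_{ca})$ are finite, and the character formula follows from (2). The graded dimension of $L_a$ is
$$(1-q)^{-n}\sum_{c=(\tau,j)}m_{ca}\dim\tau\cdot q^{\ell_c(p,k)}.$$
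It is a Laurent polynomial, and its limit at $q=1$ is the dimension in (3).
\end{proof}

\end{document}
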